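\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Hb}{\overline{H}}
\newcommand{\ub}{\overline{u}}
\newcommand{\ep}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\div}{\operatorname{div}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title[Hidden convexity of forced mean curvature flow]{Hidden convexity and stochastic homogenization of mean curvature flows of graphs with force and transport terms}
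\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the forced mean curvature flow of graphs homogenizes almost surely in general stationary ergodic media, in every dimension, when the force is large in terms of the $C^2$ size of the medium and the slope of the initial graph. Neither mixing nor isotropy is assumed. The same holds for Hamilton--Jacobi equations with a strictly convex Hamiltonian and a small gradient-dependent viscosity. These equations are not convex. We show that their solution operators nevertheless satisfy Jensen's inequality, up to an error which does not grow in time. In particular, the effective Hamiltonian is convex. In periodic media it is uniformly convex on the relevant range of slopes, and we obtain the optimal convergence rate $\ep|\log\ep|$. An example shows that the usual coercivity assumption on the force does not suffice for convexity.
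\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the limit $\ep\to0$ in the forced mean curvature flow
\begin{equation}\label{eq:mcf}
u^\ep_t=\sqrt{1+|Du^\ep|^2}\left(\ep\div\frac{Du^\ep}{\sqrt{1+|Du^\ep|^2}}+F+c\Big(\frac x\ep\Big)\right)-f\Big(\frac x\ep\Big),
\end{equation}
and in the more general equation
\begin{equation}\label{eq:gen}
u^\ep_t=\ep\nu\tr\Big\{A\Big(\frac x\ep,Du^\ep\Big)D^2u^\ep\Big\}+H\Big(\frac x\ep,Du^\ep\Big).
\end{equation}
Both are posed in $\R^n\times(0,\infty)$, $n\geq1$, with a Lipschitz initial datum $u^\ep(\cdot,0)=g$. The numbers $F>0$ and $\nu\in(0,1]$ are fixed as $\ep\to0$. The force term $c$ and the transport term $f$ are smooth, and they are bounded together with all their derivatives. For the symmetric matrix $A(x,p)$ and the function $H(x,p)$ we assume that there are constants $\Lambda\geq1$ and $\Lambda_R\geq1$, $R\geq1$, with the following properties.
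\begin{itemize}
\item[(A1)] $A$ and $H$ are smooth. On each set $\{|p|\leq R\}$ all their derivatives are bounded, and those of order $0,1,2$ are bounded by $\Lambda_R$.
\item[(A2)] $A\geq\Lambda_R^{-1}I$ and $D_p^2H\geq\Lambda_R^{-1}I$ on $\{|p|\leq R\}$.
\item[(A3)] $A\leq\Lambda I$ and $H\geq\Lambda^{-1}|p|-\Lambda$ everywhere.
\end{itemize}
We call $n$, $\Lambda$ and the $\Lambda_R$ the \emph{structural constants}. After a change of the time unit, \eqref{eq:mcf} is the case
\begin{equation}\label{eq:special}
\nu=\frac1F,\qquad A=I-\frac{p\otimes p}{1+|p|^2},\qquad H=\Big(1+\frac cF\Big)\sqrt{1+|p|^2}-\frac fF
\end{equation}
of \eqref{eq:gen}. For $F\geq1+2\sup|c|$, its structural constants depend only on $n$, $\|c\|_{C^2}$ and $\|f\|_{C^2}$.

By a \emph{solution} we mean a continuous viscosity solution such that $u^\ep-g$ is bounded on bounded time intervals. Equation \eqref{eq:mcf} has exactly one, and our statements on \eqref{eq:gen} apply to any of them.

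The medium is \emph{stationary ergodic} if the coefficients depend measurably on a point $\omega$ of a probability space $(\Omega,\PP)$ and satisfy
\[
(A,H)(x+y,p,\omega)=(A,H)(x,p,\tau_y\omega),
\]
where $(\tau_y)_{y\in\R^n}$ is a jointly measurable, measure preserving, ergodic group. All the bounds above are then required to be uniform in $\omega$.

Homogenization in such media has rested on convexity of the equation, which is lost as soon as the diffusion depends on the gradient. Our main observation is that, for small $\nu$, the \emph{solution operator} remains convex up to a bounded error. This is enough to homogenize \eqref{eq:mcf} and \eqref{eq:gen} with no assumption on the law beyond ergodicity.

\subsection{Literature}
Jang \cite{J1} studied \eqref{eq:mcf} with $\ep=1$ on bounded domains, with capillary-type boundary conditions, following \cite{JKMT}. Under a coercivity assumption on the force he proved a gradient estimate uniform in time, and from it the existence of an additive eigenvalue, which is the asymptotic speed of the flow. The coercivity assumption goes back to Lions and Souganidis \cite{LS1}, who used it to homogenize forced mean curvature flow in periodic and almost periodic media. Without it, periodic homogenization can fail \cite{CM}. The positive results pass from the gradient estimate to the speed by compactness of the domain or of the set of translates of the medium. A random medium offers no such compactness.

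For convex Hamiltonians and diffusions independent of the gradient, stochastic homogenization is well understood \cite{S,RT,LS2,KRV,LS3,AT}. Without convexity it can fail \cite{Z,FS,FFZ}, even for quasiconvex Hamiltonians when viscosity is present \cite{Jin}.

The closest results for gradient-dependent diffusions all restrict the law of the medium. Armstrong and Cardaliaguet \cite{AC} homogenized positively homogeneous quasilinear equations, including level-set forced mean curvature flow, under a finite range of dependence. They point out that no qualitative theory was available for quasilinear viscous terms. Finite range media are also the setting of \cite{Fe}; see \cite{FI} for random fields of obstacles. Cardaliaguet and Souganidis \cite{CS} treated isotropic laws. These theorems do not cover \eqref{eq:mcf}: seen as a level-set flow in $\R^{n+1}$, it takes place in a laminar medium, which is neither isotropic nor of finite range. With the matrix $A$ of \eqref{eq:special} and $H=\sqrt{1+|p|^2}-f(x)$, equation \eqref{eq:gen} is also the curvature $G$-equation without cutoff in a shear flow, with Markstein number $\nu$; see \cite{MMTXY,XYR}.

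In periodic media, the known rate for forced graphical flow is $O(\ep^{1/2})$ \cite{J2}. The same rate is optimal for general viscous Hamilton--Jacobi equations \cite{QSTY}. Liu, Tran and Yu \cite{LTY} obtained $\ep|\log\ep|$ for quadratic Hamiltonians and the Laplacian.

\subsection{Main results}
Fix $L\geq1$. Throughout, $\nu_0>0$ denotes a number depending only on $L$ and the structural constants; it is chosen in Section \ref{sec:hess}. The first result is deterministic. We write $u^\ep[g]$ for a solution with initial datum $g$.

\begin{theorem}\label{thm:jensen}
Assume {\rm(A1)--(A3)} and $\nu\leq\nu_0$. There is a constant $C$, depending only on $L$ and the structural constants, such that
\[
u^\ep\Big[\sum_{i=1}^m\alpha_ig_i\Big]\leq\sum_{i=1}^m\alpha_i\,u^\ep[g_i]+C\nu\ep\qquad\text{on }\R^n\times[0,\infty)
\]
for all $\ep>0$, all $m$, all $L$-Lipschitz functions $g_i$, and all $\alpha_i\geq0$ with $\sum\alpha_i=1$.
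\end{theorem}

The next theorem is the main result of the paper.

\begin{theorem}\label{thm:hom}
Assume {\rm(A1)--(A3)} and $\nu\leq\nu_0$, and let the medium be stationary ergodic. There are a deterministic convex Lipschitz function $\Hb:\R^n\to\R$ and an event $\Omega_0$ of probability one with the following property. For each $\omega\in\Omega_0$ and each $L$-Lipschitz $g$, the solutions $u^\ep$ of \eqref{eq:gen} converge locally uniformly on $\R^n\times[0,\infty)$ to the Lipschitz viscosity solution of
\begin{equation}\label{eq:eff}
\ub_t=\Hb(D\ub),\qquad \ub(\cdot,0)=g.
\end{equation}
\end{theorem}

By \eqref{eq:special}, this applies to the mean curvature flow.

\begin{corollary}\label{cor:mcf}
There is $F_0$, depending only on $n$, $L$, $\|c\|_{C^2}$ and $\|f\|_{C^2}$, such that for $F\geq F_0$ the conclusion of Theorem \ref{thm:hom} holds for \eqref{eq:mcf} whenever $(c,f)$ is stationary ergodic. In particular, for $\ep=1$ and $|P|\leq L$, the flow starting from the plane $P\cdot x$ has almost surely the asymptotic speed
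\[
\lim_{t\to\infty}\frac{u(x,t)}{t}=\Hb(P),
\]
which is deterministic and convex in $P$.
\end{corollary}

To our knowledge, these are the first homogenization results in dimension $n\geq2$ for a class of gradient-dependent diffusions in general stationary ergodic media. In periodic media the convexity is strict, and it determines the rate of convergence.

\begin{theorem}\label{thm:per}
Assume {\rm(A1)--(A3)} and $\nu\leq\nu_0$, and let $A,H$ be $\mathbb Z^n$-periodic in $x$. Then $\Hb$ is smooth and $D^2\Hb>0$ on $\{|P|\leq L\}$. There is a constant $C$, independent of $\ep$ and of the $L$-Lipschitz datum $g$, such that
\[
|u^\ep(x,t)-\ub(x,t)|\leq C\ep\log(2+t/\ep)\qquad\text{for all }x\in\R^n,\ t\geq0 .
\]
\end{theorem}

Example \ref{ex:log} shows that the logarithm is needed, already for \eqref{eq:mcf} with $c=f=0$. Example \ref{ex:nonconvex} shows that $\Hb$ can be nonconvex for a constant, hence coercive, force. Thus the largeness of $F$ cannot be replaced by coercivity in Theorems \ref{thm:jensen} and \ref{thm:per}.

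Our threshold depends on the slope bound $L$, and we do not know whether this is necessary. We do not treat level-set flows whose fronts cease to be graphs.

\subsection{Discussions and our main ideas}
Let $u(x,s,t)$ be solutions whose initial data are affine in a parameter $s$. For a convex equation, the maximum principle gives $u_{ss}\geq0$. Here the equation for $u_{ss}$ contains the term $2\tr\{(D_pA\cdot Du_s)D^2u_s\}$, which has no sign. It is not small when $\nu$ is small, because solutions develop layers in which $\nu D^2u$ is of order one.

We instead prove a lower bound for the full Hessian of $u$ in $(x,s)$. Three things make this work. First, at a null vector of the matrix under consideration, the mixed derivatives are determined by the null vector itself, and they are small. Second, we may extend the null vector to a vector field, and one choice cancels the bad term exactly. Third, what remains is absorbed by the convexity of $H$ where $D^2u$ is small, and by a concave function of $Du$ where $D^2u$ is large. All errors are absorbed by terms acting in the $x$-directions. Hence the bound in the $s$-direction does not deteriorate in time.

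The tools have classical origins. We use Hamilton's maximum principle for tensors, with the freedom in extending the null vector exploited by Andrews \cite{An}. Multipliers depending on the gradient are common in second derivative estimates, and maximum principles for convexity in space go back to Korevaar \cite{Ko}.

With Theorem \ref{thm:jensen} in hand, we adapt the weak limit argument of Lions and Souganidis \cite{LS3} (see also \cite{KRV}). It gives convergence in the mean and an almost sure upper bound. The almost sure lower bound is usually taken from the subadditive ergodic theorem. We use instead the fact that a Lipschitz function is nearly affine at most points and scales, in the spirit of Dorronsoro \cite{D}.

\subsection*{Organization of the paper}
Section \ref{sec:hess} contains the Hessian estimate and the proof of Theorem \ref{thm:jensen}. Theorem \ref{thm:hom} is proved in Section \ref{sec:random}. Section \ref{sec:per} treats periodic media and the examples. Appendix \ref{app:A} collects standard facts on the Cauchy problem, and Appendix \ref{app:B} proves the lemma on affine approximation.

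\section{Hessian estimates}\label{sec:hess}

If $u^\ep$ solves \eqref{eq:gen}, then $(\ep\nu)^{-1}u^\ep(\ep\nu x,\ep\nu t)$ solves an equation with unit viscosity and coefficients $A(\nu x,p)$, $H(\nu x,p)$. From now on we call these coefficients $A,H$, and we write $\ep$ for $\ep\nu$. Thus we study
\begin{equation}\label{eq:unit}
u_t=\Phi(x,Du,D^2u):=\tr\{A(x,Du)D^2u\}+H(x,Du),
\end{equation}
and \eqref{eq:gen} reads $u^\ep_t=\Phi(x/\ep,Du^\ep,\ep D^2u^\ep)$. Assumptions (A1)--(A3) hold with the same structural constants. In addition, on $\{|p|\leq R\}$,
\begin{equation}\label{eq:slow}
\text{the derivatives of $A,H$ of order $\leq2$ involving $x$ are bounded by }\nu\Lambda_R.
\end{equation}

We set notations. The symbol $D$ refers to $x$ only, and $\langle x\rangle=\sqrt{1+|x|^2}$. Let $u(x,s,t)$ be a smooth family of solutions of \eqref{eq:unit}, and put $X=D^2u$. With summation over repeated indices, the linearized operator is
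\[
\cL=\partial_t-A^{ij}\partial_{ij}-B^k\partial_k,\qquad B^k=\tr\{A_{p_k}X\}+H_{p_k}.
\]
For $\xi=(z,\sigma)\in\R^n\times\R$ let $u_\xi=z\cdot Du+\sigma u_s$. Given $R\geq1$, $\beta>0$ and $N\geq0$, we define, where $|Du|\leq R$,
\[
b=\beta\Big(3-\frac{|Du|^2}{R^2}\Big)\in[2\beta,3\beta],\qquad M(\xi)=u_{\xi\xi}+b|z|^2+N\sigma^2 .
\]
For $z,q\in\R^n$, let $\partial=z\cdot D_x+q\cdot D_p$ act on $A(x,p)$ and $H(x,p)$, with $z,q$ held constant. Put $\Gamma=\frac12(\partial A)A^{-1}$ and
\begin{equation}\label{eq:E}
\cE(z,q)=\tr\{(\partial^2A)X\}+\partial^2H+|z|^2\cL b-4z\cdot\Gamma A\,Db-2\tr\{\Gamma^{T}(X+bI)\Gamma A\}.
\end{equation}
This is a quadratic form in $(z,q)$.

\begin{lemma}\label{lem:point}
Fix $s$ and a point $(x_0,t_0)$ at which $|Du|\leq R$.

{\rm(i)} Let $\xi=(z,\sigma)$, and let $q=Du_\xi$ and $\Gamma$ be evaluated at $(x_0,t_0)$. Put $\xi(x)=(z+\Gamma(x-x_0),\sigma)$ and $m(x,t)=M(\xi(x))$. Then, at $(x_0,t_0)$,
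\[
\cL m=\cE(z,q)-2\,\Gamma B\cdot(q+bz).
\]

{\rm(ii)} There are $\beta_R\in(0,\frac13]$ and $\kappa_R\in(0,1]$, depending only on $R$ and the structural constants, such that if
\begin{equation}\label{eq:small}
\beta\leq\beta_R\quad\text{and}\quad\nu\leq\kappa_R\beta^2,
\end{equation}
then $\cE(z,-bz)\geq\Lambda_R^{-1}\beta^2|z|^2$ for all $z\in\R^n$.
\end{lemma}

\begin{proof}
(i) Let $Y=D^2u_\xi$. Differentiating \eqref{eq:unit} twice in the constant direction $\xi$ gives
\begin{equation}\label{eq:twice}
\cL u_{\xi\xi}=2\tr\{(\partial A)Y\}+\tr\{(\partial^2A)X\}+\partial^2H.
\end{equation}
We view $M$ as a bilinear form, and write $M_i$ for its derivative in $x_i$. With $\eta_j=(\Gamma e_j,0)$, the product rule gives
\[
\cL m=(\cL M)(\xi,\xi)-4A^{ij}M_i(\eta_j,\xi)-2A^{ij}M(\eta_i,\eta_j)-2B^kM(\eta_k,\xi).
\]
Here $(\cL M)(\xi,\xi)=\cL u_{\xi\xi}+|z|^2\cL b$, and
\begin{align*}
A^{ij}M_i(\eta_j,\xi)&=\tr\{Y\Gamma A\}+z\cdot\Gamma A\,Db,\\
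A^{ij}M(\eta_i,\eta_j)&=\tr\{\Gamma^T(X+bI)\Gamma A\},\\
B^kM(\eta_k,\xi)&=\Gamma B\cdot(q+bz).
\end{align*}
Since $4\Gamma A=2\,\partial A$, the terms containing $Y$ cancel. This proves (i).

(ii) In this part, $C$ depends only on $R$ and the structural constants. Suppose $\nu\leq\beta^2\leq1$ and $q=-bz$, so that $2\beta|z|\leq|q|\leq3\beta|z|$. By (A1), (A2) and \eqref{eq:slow},
\[
|\Gamma|\leq C\beta|z|,\qquad|\partial^2A|\leq C\beta^2|z|^2,\qquad\partial^2H\geq(4\Lambda_R^{-1}\beta^2-C\nu)|z|^2 .
\]
Also $|Db|\leq C\beta|X|$. Since $\cL u_k=\tr\{A_{x_k}X\}+H_{x_k}$,
\[
\cL b=\frac{2\beta}{R^2}\big(\tr\{XAX\}-u_k\cL u_k\big)\geq\frac{2\beta}{R^2\Lambda_R}|X|^2-C\beta^3(1+|X|).
\]
Inserting these bounds in \eqref{eq:E} and using Young's inequality, we obtain
\begin{align*}
\cE(z,-bz)&\geq\Big(\frac{4\beta^2}{\Lambda_R}-C\nu+\frac{2\beta}{R^2\Lambda_R}|X|^2-C\beta^2|X|-C\beta^3\Big)|z|^2\\
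&\geq\Big(\frac{4\beta^2}{\Lambda_R}-C\nu-C\beta^3\Big)|z|^2 .
\end{align*}
The claim follows for small $\beta_R$ and $\kappa_R$.
\end{proof}

Note that no bound on $X$ was used in (ii).

\begin{proposition}\label{prop:max}
Assume \eqref{eq:small} and fix $s$. Suppose that $|Du|\leq R$ on $\R^n\times[0,T]$, and that the derivatives of $u$ in $(x,s)$ of order two and higher are bounded there. If $M\geq0$ at $t=0$, then $M\geq0$ on $\R^n\times[0,T]$.
\end{proposition}

\begin{proof}
Let $\gamma=\delta e^{\mu t}\langle x\rangle$ with $\delta,\mu>0$, and let $M^\gamma(\xi)=M(\xi)+\gamma|\xi|^2$. This form is positive definite at $t=0$ and for large $|x|$. If it is not positive definite everywhere, there are a first time $t_0>0$, a point $x_0$, and a unit null vector $\xi=(z,\sigma)$ of $M^\gamma$ at $(x_0,t_0)$. The first $n$ components of the null vector equation read
\[
q+bz=-\gamma z,\qquad q=Du_\xi .
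\]
Take $\xi(x)$ and $m$ as in Lemma \ref{lem:point}(i). The function $m^\gamma=m+\gamma|\xi(x)|^2$ is nonnegative for $t\leq t_0$ and vanishes at $(x_0,t_0)$. Hence $\cL m^\gamma\leq0$ there.

Let $C_u$ denote constants that may depend on the bounds for $u$, but not on $\delta$, $\mu$ or $(x_0,t_0)$. The quantities $q$, $\Gamma$, $B$ and the coefficients of $\cE$ are bounded by $C_u$. Also $|q+bz|\leq\gamma$ and $|D\gamma|+|D^2\gamma|\leq C_u\gamma$. By Lemma \ref{lem:point},
\[
\cL m\geq\cE(z,-bz)-C_u\gamma\geq-C_u\gamma,\qquad\cL\big(\gamma|\xi(x)|^2\big)\geq(\mu-C_u)\gamma .
\]
For large $\mu$ this is a contradiction. Thus $M^\gamma>0$, and we let $\delta\to0$.
\end{proof}

Let $\cX$ be the class of smooth functions on $\R^n$ whose derivatives of positive order are bounded. For $g\in\cX$, let $S_tg$ be the classical solution of \eqref{eq:unit} given by Appendix \ref{app:A}. It satisfies $S_t(g+a)=S_tg+a$ for constants $a$. We use the convex sets
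\[
\cK(L,\beta)=\{g\in\cX:\ |Dg|\leq L,\ -\beta I\leq D^2g\leq LI\}.
\]
For $L\geq1$ put
\[
M_0=n\Lambda L+\Lambda_L,\qquad R(L)=\Lambda\big(M_0+(n+1)\Lambda\big)+L+1,\qquad L'=\Lambda_{R(L)}R(L).
\]
We call $(L,\beta)$ \emph{admissible} if \eqref{eq:small} holds with $R=R(L)$.

\begin{proposition}\label{prop:main}
Let $(L,\beta)$ be admissible.

{\rm(i)} If $g\in\cK(L,\beta)$, then $S_tg$ exists for all $t\geq0$, belongs to $\cK(L',3\beta)$, and satisfies $|\partial_tS_tg|\leq L'$.

{\rm(ii)} If $g=\sum\alpha_ig_i$ is a finite convex combination of functions $g_i\in\cK(L,\beta)$, then
\[
S_tg\leq\sum\alpha_iS_tg_i+2L^2/\beta\qquad\text{for all }t\geq0 .
\]

{\rm(iii)} There is $K\geq1$, depending only on $L$ and the structural constants, with the following property. If $g_1,g_2\in\cK(L,\beta)$ and $g_1\leq g_2$ in $B(x_0,r)$, then
\[
S_tg_1(x_0)\leq S_tg_2(x_0)+2L\,e^{1+Kt-r}.
\]
In particular, the last term is at most $2L$ if $r\geq Kt+1$.
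\end{proposition}

\begin{proof}
Let $R=R(L)$.

(i) Put $u=S_tg$. We have $\cL u_t=0$ and $|u_t(\cdot,0)|\leq M_0$, so $|u_t|\leq M_0$. As long as $|Du|\leq R$, Proposition \ref{prop:max}, applied to a family constant in $s$, gives $D^2u\geq-3\beta I\geq-I$. The equation and (A3) then give
\[
\Lambda^{-1}|Du|-\Lambda\leq H(x,Du)\leq M_0+n\Lambda,
\]
so that $|Du|\leq R-1$. By continuity, these bounds hold for all times, and the solution is global. Finally, $D^2u+I\geq0$ and $\tr\{A(D^2u+I)\}\leq M_0+(n+1)\Lambda\leq R$. Hence $D^2u\leq L'I$ by (A2).

(ii) Fix $i$, and let $u(\cdot,s,t)=S_t(g+s(g_i-g))$ for $s\in[0,1]$. These data belong to $\cK(L,\beta)$. With $N=4L^2/\beta$ we have, at $t=0$,
\[
M(\xi)\geq\beta|z|^2-4L|z||\sigma|+N\sigma^2\geq0 .
\]
Proposition \ref{prop:max}, with $z=0$, gives $u_{ss}\geq-N$ for all times. Therefore
\[
S_tg_i\geq S_tg+\varphi_i-N/2,\qquad\varphi_i:=u_s|_{s=0}.
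\]
All the $\varphi_i$ solve the same linear equation, namely the linearization at $S_tg$, and $\varphi_i(\cdot,0)=g_i-g$. Thus $\sum\alpha_i\varphi_i$ is a solution with zero initial datum, bounded on bounded time intervals. It vanishes, and (ii) follows.

(iii) By (i), the difference $w=S_tg_1-S_tg_2$ solves a linear equation $w_t=\tr\{\tilde AD^2w\}+\tilde B\cdot Dw$. Here $0\leq\tilde A\leq\Lambda I$, and $\tilde B$ is bounded in terms of $L$ and the structural constants. For large $K$, the function $2Le^{\langle x-x_0\rangle+Kt-r}$ is a supersolution. At $t=0$ it lies above $2L(|x-x_0|-r)_+\geq w$. Since $w$ grows at most linearly, the maximum principle applies.
\end{proof}

We now fix the constants. Given $L$, let $L_1=L'$ and $L_2=L_1'$. Choose first $\beta$ and then $\nu_0$ so small that
\[
(L,\beta),\quad(L_1,\beta),\quad(L_2,3\beta)\quad\text{are admissible for all }\nu\leq\nu_0 .
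\]
Put $\cK=\cK(L_2,3\beta)$. This set contains the evolutions of all data in $\cK(L_1,\beta)$, and Proposition \ref{prop:main} applies to it. From now on, $K$ is the constant of Proposition \ref{prop:main}(iii) for $\cK$.

\begin{proof}[Proof of Theorem \ref{thm:jensen}]
Let $\eta\geq0$ be a standard mollifier supported in $B(0,1)$, and let $\eta_r=r^{-n}\eta(\cdot/r)$. For an $L$-Lipschitz $g$, put
\[
g^\sharp=\big(\ep^{-1}g(\ep\,\cdot)\big)*\eta_\ell,\qquad\ell=C_nL/\beta .
\]
For a suitable dimensional constant $C_n$, we have $g^\sharp\in\cK(L,\beta)$. Moreover, $g^\sharp$ differs from $\ep^{-1}g(\ep\,\cdot)$ by at most $L\ell$. By Lemma \ref{lem:comp},
\begin{equation}\label{eq:reduce}
\big|u^\ep[g](x,t)-\ep\,(S_{t/\ep}g^\sharp)(x/\ep)\big|\leq L\ell\ep .
\end{equation}
The map $g\mapsto g^\sharp$ is linear. The theorem therefore follows from Proposition \ref{prop:main}(ii), with $C=2L^2/\beta+2L\ell$. Recall that $\ep$ here stands for the original $\ep\nu$.
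\end{proof}

\section{The additive eigenvalue problem in random media}\label{sec:random}

In this section the medium is stationary ergodic. For $|P|\leq L_1$, let $u^P$ be the solution of \eqref{eq:unit} with datum $P\cdot x$, and let $w^P=u^P-P\cdot x$. By uniqueness,
\[
w^P(x,t,\omega)=w^P(0,t,\tau_x\omega).
\]
Moreover, $u^P(\cdot,t)\in\cK$, $|w^P_t|\leq L_2$ and $|Dw^P|\leq2L_2$. By Appendix \ref{app:A}, all derivatives of $u^P$ of positive order are bounded uniformly in $(x,t,\omega)$.

\begin{proposition}\label{prop:eigen}
There is a convex Lipschitz function $\Hb$ on $\{|P|\leq L_1\}$ with the following properties.

{\rm(i)} Almost surely, for all $|P|\leq L_1$ and all $\rho>0$,
\[
\limsup_{t\to\infty}\ \sup_{|x|\leq\rho t}\frac{w^P(x,t)}t\leq\Hb(P).
\]

{\rm(ii)} The random variables $Z_t=\sup_{|P|\leq L_1}|t^{-1}w^P(0,t)-\Hb(P)|$ satisfy $\E Z_t\to0$ as $t\to\infty$.
\end{proposition}

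\begin{proof}
Fix $P$ and drop it from the notation. Let $\lambda=\liminf_{t\to\infty}t^{-1}\E w(0,t)$, and choose increasing integers $T_k\to\infty$ along which this lower limit is attained.

\emph{Step 1. Averaging in time.} Put
\[
g_k(x)=\frac1{T_k}\sum_{j=0}^{T_k-1}\big(u(x,j)-u(0,j)\big),\qquad\zeta_k=\frac{w(0,T_k)}{T_k}.
\]
After passing to a subsequence, $(g_k,\zeta_k)$ converges weakly in
\[
L^2(\R^n\times\Omega,\,e^{-|x|}dx\,d\PP)\times L^2(\Omega)
\]
to a pair $(G,\zeta)$. Since $|\zeta_k\circ\tau_y-\zeta_k|\leq2L_2|y|/T_k$, the limit $\zeta$ is invariant under translations. By ergodicity, $\zeta=\lambda$.

By Mazur's lemma, there are finite convex combinations $(G_k,\tilde\zeta_k)$ of the pairs $(g_l,\zeta_l)$, $l\geq k$, with deterministic weights, which converge strongly to $(G,\lambda)$. Along a subsequence, almost surely, $\tilde\zeta_k\to\lambda$ and $G_k\to G$ in $L^2_{\rm loc}$. The uniform derivative bounds improve this to convergence in $C^\infty_{\rm loc}$, and $G\in\cK$.

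Each $DG_k$ is stationary with mean $P$, because $w(\cdot,j)$ is stationary and bounded. Hence the same is true of $DG$. By the ergodic theorem, almost surely, the gradients of the equi-Lipschitz functions $\delta G(\cdot/\delta)$ converge weakly to $P$ as $\delta\to0$. Since $G(0)=0$, we get
\begin{equation}\label{eq:sublinear}
G(x)-P\cdot x=o(|x|)\quad\text{as }|x|\to\infty,\quad\text{almost surely.}
\end{equation}

\emph{Step 2. The function $G$ moves with speed at most $\lambda$.} Let $m$ be a positive integer. For every positive integer $T$,
\begin{align*}
\sum_{j=0}^{T-1}\big(u(x,j+m)-u(x,j)\big)&=\sum_{i=0}^{m-1}\big(w(x,T+i)-w(x,i)\big)\\
&\leq m\,w(0,T)+2L_2m(m+|x|).
\end{align*}
The function $G_k$ is a finite convex combination of the functions $u(\cdot,j)-u(0,j)\in\cK$. Proposition \ref{prop:main}(ii) therefore gives
\[
S_mG_k(x)\leq G_k(x)+m\tilde\zeta_k+\frac{2L_2m(m+|x|)}{T_k}+C,
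\]
where $C$ is independent of $m$ and $k$. By Proposition \ref{prop:main}(iii), $S_mG_k\to S_mG$ pointwise. Thus, almost surely,
\begin{equation}\label{eq:super}
S_mG\leq G+m\lambda+C\qquad\text{for all }m .
\end{equation}

\emph{Step 3. Conclusion.} Let $|x|\leq\rho m$. By \eqref{eq:sublinear}, $P\cdot y\leq G(y)+o(m)$ for $y\in B(x,Km+1)$, uniformly in $x$. By Proposition \ref{prop:main}(iii), \eqref{eq:super} and \eqref{eq:sublinear},
\[
u(x,m)\leq S_mG(x)+o(m)\leq P\cdot x+m\lambda+o(m).
\]
As $w_t$ is bounded, this proves (i) for the fixed $P$, with $\Hb(P):=\lambda$. By bounded convergence, $\E(t^{-1}w(0,t)-\lambda)_+\to0$. Together with the definition of $\lambda$, this gives $\E|t^{-1}w(0,t)-\lambda|\to0$.

Proposition \ref{prop:main}(ii), applied to linear data, shows that $\Hb$ is convex. Proposition \ref{prop:main}(iii) gives
\[
|w^P(x,t)-w^Q(x,t)|\leq(Kt+1)|P-Q|+2L_2 .
\]
Hence $\Hb$ is Lipschitz, (i) holds for all $P$ outside a single null set, and (ii) follows by taking finite nets of slopes.
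\end{proof}

We extend $\Hb$ to a convex Lipschitz function on $\R^n$. For a Lipschitz function $v$ on $\R^n$ and $r>0$, we write $v_r=v*\eta_r$ and
\[
e_r[v](x)=\frac1r\sup_{|y|\leq r}\big|v(x+y)-v(x)-Dv_r(x)\cdot y\big| .
\]
The following lemma is proved in Appendix \ref{app:B}.

\begin{lemma}\label{lem:flat}
If $v$ is $L_1$-Lipschitz, then for every $\rho\geq1$,
\[
\sum_{k\geq0:\ 2^k\leq\rho}\ \int_{B(0,\rho)}e_{2^k}[v]^{\,n+2}\,dx\leq C(n,L_1)\rho^n .
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:hom}]
For $k\geq1$ put $t_k=(2^k-1)/K$. Let $\Omega_0$ be an event of probability one on which Proposition \ref{prop:eigen}(i) holds and on which, for every $k$,
\begin{equation}\label{eq:ergodic}
Z_{t_k}(\tau_{x/\ep}\omega)\rightharpoonup\E Z_{t_k}\quad\text{weakly in }L^2_{\rm loc}(\R^n)\text{ as }\ep\to0 .
\end{equation}
Such an event exists by the ergodic theorem.

Fix $\omega\in\Omega_0$ and $g$. Let $u(\cdot,t)=S_tg^\sharp$, which depends on $\ep$, and let $v^\ep(x,t)=\ep u(x/\ep,t/\ep)$. By \eqref{eq:reduce}, it suffices to consider $v^\ep$. These functions are $L_1$-Lipschitz in $x$ and in $t$. Let $\ub$ be a locally uniform limit along a sequence $\ep\to0$. Then $\ub(\cdot,0)=g$. Since \eqref{eq:eff} has only one Lipschitz viscosity solution, it remains to show that $\ub$ is one.

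\emph{Step 1. $\ub$ is a subsolution.} Suppose that $\ub-\varphi$ has a local maximum at $(x_0,t_0)$, where $\varphi$ is smooth and $t_0>0$. Let $P=D\varphi(x_0,t_0)$, so that $|P|\leq L_1$. For small $h>0$ and $|y-x_0|\leq2Kh$,
\[
\ub(y,t_0-h)\leq\ub(x_0,t_0)+P\cdot(y-x_0)-h\varphi_t(x_0,t_0)+o(h).
\]
We apply Proposition \ref{prop:main}(iii) to $u(\cdot,(t_0-h)/\ep)$ and an affine function of slope $P$, in the ball $B(x_0/\ep,2Kh/\ep)$ and for a time $h/\ep$. Letting $\ep\to0$, we obtain
\[
0\leq-h\varphi_t(x_0,t_0)+o(h)+\limsup_{\ep\to0}\ep\,w^P(x_0/\ep,h/\ep).
\]
By Proposition \ref{prop:eigen}(i), the last term is at most $h\Hb(P)$. Hence $\varphi_t\leq\Hb(D\varphi)$ at $(x_0,t_0)$.

\emph{Step 2. $\ub_t\geq\Hb(D\ub)$ almost everywhere.} Let $r=2^k$ and $T=t_k$, so that $r=KT+1$ and $r/T\leq2K$. At a point $(x,t)$, put $Q=Du_r(x,t)$, where the mollification is in space. Then $|Q|\leq L_1$, and on $B(x,r)$,
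\[
u(y,t)\geq u(x,t)+Q\cdot(y-x)-r\,e_r[u(\cdot,t)](x).
\]
Proposition \ref{prop:main}(iii) gives
\[
u(x,t+T)-u(x,t)\geq w^Q(x,T)-r\,e_r[u(\cdot,t)](x)-2L_2,
\]
and therefore
\begin{equation}\label{eq:step}
\frac{u(x,t+T)-u(x,t)}T\geq\Hb(Du_r(x,t))-Z_T(\tau_x\omega)-2K\,e_r[u(\cdot,t)](x)-\frac{2L_2}T .
\end{equation}

Take $0\leq\psi\in C_c^\infty(\R^n\times(0,\infty))$ and a positive integer $J$. Multiply \eqref{eq:step} by $\ep^{n+1}\psi(\ep x,\ep t)$, integrate, and average over $k=J+1,\dots,2J$. Then let $\ep\to0$ with $J$ fixed. The terms behave as follows.
\begin{itemize}
\item The left side tends to $\iint\psi\,\ub_t$.
\item For each $k$, $(Du_r)(x/\ep,t/\ep)$ converges weakly to $D\ub$. Since $\Hb$ is convex, the first term on the right has lower limit at least $\iint\psi\,\Hb(D\ub)$.
\item The term containing $Z_T$ is handled by \eqref{eq:ergodic}.
\item By Lemma \ref{lem:flat} and H\"older's inequality, the averaged term containing $e_r$ is at most $C_\psi J^{-1/(n+2)}$ for small $\ep$.
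\end{itemize}
We conclude that
\[
\iint\psi\big(\ub_t-\Hb(D\ub)\big)\geq-C_\psi\Big(\sup_{k>J}\E Z_{t_k}+J^{-\frac1{n+2}}+2^{-J}\Big),
\]
with $C_\psi$ independent of $J$. By Proposition \ref{prop:eigen}(ii), the right side tends to $0$ as $J\to\infty$.

\emph{Step 3. $\ub$ is a supersolution.} By Step 2 and the convexity of $\Hb$, the space-time mollifications of $\ub$ are classical supersolutions. The stability of viscosity solutions completes the proof.
\end{proof}

\section{Periodic cases}\label{sec:per}

A periodic medium becomes stationary ergodic after a uniform random shift, so $\Hb$ is already defined. Let $\mathbb T$ be the torus of periods.

\subsection{Uniform convexity}

\begin{proposition}\label{prop:strict}
For $|P|\leq L_1$ there is a periodic solution $\chi(\cdot,P)$ of
\begin{equation}\label{eq:cell}
\Phi(x,P+D\chi,D^2\chi)=\Hb(P).
\end{equation}
The functions $\chi$ and $\Hb$ are smooth on $\mathbb T\times\{|P|\leq L_1\}$ and $\{|P|\leq L_1\}$, and $D^2\Hb>0$ there.
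\end{proposition}

\begin{proof}
The function $w^P_t$ solves a uniformly parabolic linear equation on $\mathbb T$ with bounded coefficients and no zeroth order term. By the Harnack inequality it converges to a constant, which must be $\Hb(P)$. Any subsequential limit $\chi$ of $w^P(\cdot,t)-w^P(0,t)$ solves \eqref{eq:cell}, and $P\cdot x+\chi\in\cK$.

By the strong maximum principle, the constant in \eqref{eq:cell} is unique, and so is the solution with $\chi(0)=0$. The linearized operator has only the constants in its kernel, and its range contains no nonzero constant. The implicit function theorem thus shows that the solution and the constant are smooth in $P$, and that they extend smoothly to a neighborhood of the closed ball.

Fix $P$ and a unit vector $e$, and consider at $s=0$ the family of solutions
\[
u(x,s,t)=(P+se)\cdot x+t\Hb(P+se)+\chi(x,P+se).
\]
Define $b$ and $M$ with $R=R(L_2)$, with $3\beta$ in place of $\beta$, and with $N=0$. Then $X+bI\geq3\beta I$. Hence $M((z,1))$ has the unique minimizer
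\[
z_*(x)=-(X+bI)^{-1}Du_s,
\]
at which $q=-bz_*$. The minimum is
\[
m_*(x,t)=t\,D^2\Hb(P)e\cdot e+\mu(x),
\]
where $\mu$ is smooth and periodic.

For any $x_0$, the function $m$ of Lemma \ref{lem:point}(i) with $\xi=(z_*(x_0),1)$ touches $m_*$ from above along $\{x=x_0\}$. Thus $\cL m_*\geq\cL m$ there, and Lemma \ref{lem:point} yields
\[
D^2\Hb(P)e\cdot e+\cL\mu\geq\Lambda_R^{-1}(3\beta)^2|z_*|^2\qquad\text{on }\mathbb T .
\]
Suppose that $D^2\Hb(P)e\cdot e\leq0$. Then $\cL\mu\geq0$, so $\mu$ is constant by the strong maximum principle, and $z_*\equiv0$. This gives $Du_s\equiv0$. But $Du_s$ has mean $e$, a contradiction.
\end{proof}

\subsection{The convergence rate}

\begin{proof}[Proof of Theorem \ref{thm:per}]
The first assertion is Proposition \ref{prop:strict}. In this proof, $C$ is independent of $\ep$ and $g$.

\emph{Step 1. Smooth solutions of the effective equation.} Let $I_0(P)=-\log(1-|P|^2/L_1^2)$. For $\tau\geq0$ put
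\[
\Psi=\tau\Hb+\ep I_0,\qquad\varphi(x,\tau)=\max_{|P|<L_1}\{P\cdot x-\Psi(P)\}.
\]
Then $\varphi$ is smooth, $|D\varphi|<L_1$, and $\varphi_\tau=-\Hb(D\varphi)$. By Proposition \ref{prop:strict},
\[
D^2\varphi=(D^2\Psi)^{-1}\leq C(\tau+\ep)^{-1}I.
\]
On each line, $I_0$ has the form $-\log(s-s_1)-\log(s_2-s)+{\rm const}$. Hence
\[
|D^3I_0(k,k,k)|\leq2\,D^2I_0(k,k)^{3/2}.
\]
For a unit vector $h$ and $k=D^2\varphi\,h$, we have $D^3\varphi(h,h,h)=-D^3\Psi(k,k,k)$ and $\ep D^2I_0(k,k)\leq D^2\varphi(h,h)$. It follows that
\[
|D^3\varphi|\leq C\tau(\tau+\ep)^{-3}+C\ep^{-1/2}(\tau+\ep)^{-3/2}.
\]
In particular,
\begin{equation}\label{eq:phibounds}
\ep|D^2\varphi|+\ep^2|D^3\varphi|\leq\frac{C\ep}{\tau+\ep}.
\end{equation}

\emph{Step 2. Barriers.} Let $\psi(x,t)$ be either $\varphi(x-y,\tau)$ with $\tau=t_0-t$, or $-\varphi(y-x,\tau)$ with $\tau=t$. In both cases $\psi_t=\Hb(D\psi)$. Put $\psi^\ep=\psi+\ep\chi(x/\ep,D\psi)$. By \eqref{eq:phibounds},
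\[
\psi^\ep_t-\Hb(D\psi),\qquad D\psi^\ep-D\psi-(D_x\chi)(x/\ep,D\psi),\qquad\ep D^2\psi^\ep-(D_x^2\chi)(x/\ep,D\psi)
\]
are all bounded by $C\ep/(\tau+\ep)$. By \eqref{eq:cell},
\[
|\psi^\ep_t-\Phi(x/\ep,D\psi^\ep,\ep D^2\psi^\ep)|\leq\frac{C\ep}{\tau+\ep}.
\]
We integrate this error in time and use Lemma \ref{lem:comp}. If $g\leq\psi(\cdot,0)+a$ for a constant $a$, we obtain
\begin{equation}\label{eq:barrier}
u^\ep(\cdot,t_0)\leq\psi(\cdot,t_0)+a+C\ep\log(2+t_0/\ep).
\end{equation}
The corresponding lower bound holds if $g\geq\psi(\cdot,0)+a$.

\emph{Step 3. Comparison with the Hopf--Lax formula.} Let $\ell_\rho(x,\tau)=\max_{|P|\leq\rho}\{P\cdot x-\tau\Hb(P)\}$. Since $L<L_1$,
\[
\ell_L-C\ep\leq\varphi\leq\ell_{L_1}.
\]
The function $\ell_\rho(\cdot,\tau)$ is the infimal convolution of $(\tau\Hb)^*$ with $\rho|\cdot|$. As $g$ is $L$-Lipschitz, the Hopf--Lax formula can be written
\[
\ub(x,t)=\sup_y\{g(y)-\ell_\rho(y-x,t)\}\qquad\text{for any }\rho\geq L .
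\]

Fix $(x_0,t_0)$. Taking $\rho=L$ gives $g\leq\ub(x_0,t_0)+\varphi(\cdot-x_0,t_0)+C\ep$. We use the first barrier with $y=x_0$. Since $\varphi(0,0)=0$, \eqref{eq:barrier} gives
\[
u^\ep(x_0,t_0)\leq\ub(x_0,t_0)+C\ep\log(2+t_0/\ep).
\]
Next, for every $y$ we have $g\geq g(y)-L|y-\cdot|\geq g(y)-\varphi(y-\cdot,0)-C\ep$. The second barrier gives
\[
u^\ep(x_0,t_0)\geq g(y)-\ell_{L_1}(y-x_0,t_0)-C\ep\log(2+t_0/\ep).
\]
Taking the supremum over $y$ finishes the proof.
\end{proof}

\subsection{Two examples}
Both examples refer to \eqref{eq:mcf} in its original variables.

\begin{example}\label{ex:log}
Let $c=f=0$ and $g=-|x|$. By rescaling time and $\ep$, we may take $F=1$. Then $\ub(0,t)=t$. Let $r(t)$ solve $r'=1+n\ep/r$ with $r(0)=0$, and put
\[
v(x,t)=\begin{cases}\sqrt{r^2-|x|^2}-\sqrt2\,(r-t),&|x|\leq r/\sqrt2,\\ \sqrt2\,t-|x|,&|x|\geq r/\sqrt2.\end{cases}
\]
This function is $C^1$ for $t>0$, and $v(\cdot,0)=g$. Write $W=\sqrt{1+|Dv|^2}$. In the outer region, $v_t=W$ and the curvature term is nonpositive. In the inner region,
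\[
v_t-W\Big(1-\frac{n\ep}r\Big)=\frac{n\ep}r\,(2W-\sqrt2)>0 .
\]
Hence $v$ is a viscosity supersolution, and
\[
u^\ep(0,t)\leq v(0,t)=t-(\sqrt2-1)(r-t).
\]
From $r\geq\sqrt{2n\ep t}$ and the differential equation we get $r\leq t+\sqrt{2n\ep t}\leq2t+n\ep/2$. Integrating once more,
\[
r-t\geq\frac{n\ep}2\log\Big(1+\frac{4t}{n\ep}\Big).
\]
Thus the rate in Theorem \ref{thm:per} is optimal.
\end{example}

\begin{example}\label{ex:nonconvex}
Let $n=2$, $F=1$, $c=0$ and $\ep=1$. Let $\vartheta(x_1)$ be smooth, odd and $1$-periodic, with $|\vartheta|\leq1$, and put $f=\vartheta'+\sec\vartheta$. We look for solutions $\lambda t+P_2x_2+\chi(x_1)$ with $\chi$ periodic. With $m=\sqrt{1+P_2^2}$ and $\chi'=m\tan\Theta$, the equation becomes
\[
m\Theta'+m\sec\Theta-f=\lambda .
\]
For $m=1$, it is solved by $\Theta=\vartheta$ and $\lambda=0$. As in Proposition \ref{prop:strict}, the implicit function theorem gives a smooth branch for $m$ near $1$. By comparison, $\lambda$ is the asymptotic speed for the slope $(0,P_2)$.

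Differentiate the equation at $m=1$, and integrate it against the periodic function $\zeta=\exp\int_0^{x_1}\sec\vartheta\tan\vartheta$. This gives
\[
\frac{d\lambda}{dm}\int_0^1\zeta=\int_0^1\zeta\,(\vartheta'+\sec\vartheta)=\int_0^1\zeta\sec\vartheta\,(1-\vartheta\tan\vartheta).
\]
We have $e^{-3}\leq\zeta\leq e^3$ and $\tan1>1$. Hence the right side is negative if $|\vartheta|=1$ outside a set of sufficiently small measure. The speed then has a strict local maximum at $P_2=0$, so it is not convex.
\end{example}

\appendix

\section{The Cauchy problem}\label{app:A}

We use the following facts from the classical theory of quasilinear parabolic equations, applied to $u-g$; see \cite[Chapter VI]{LSU} and \cite[Chapter XII]{L}.

For $g\in\cX$, equation \eqref{eq:unit} has a unique classical solution on a maximal interval $[0,T_*)$ such that $u-g$ and all its derivatives are bounded on $\R^n\times[0,T]$ for each $T<T_*$. If $Du$ and $u_t$ stay bounded, then $T_*=\infty$. In that case, the H\"older estimate for the gradient and the Schauder estimates bound all derivatives of positive order, uniformly in time. The bounds depend only on those for $Du$ and $u_t$, on (A1)--(A3), and on the derivatives of $g$.

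The solution depends continuously on the coefficients, which gives measurability in $\omega$. Suppose that $g,h\in\cX$, and that the solutions with data $g+sh$, $s\in[0,1]$, exist on $[0,T]$. Then $u-g-sh$ is smooth in $(x,s,t)$, with bounded derivatives.

\begin{lemma}\label{lem:comp}
Let $U$ be a solution of \eqref{eq:gen}. Let $\psi$ be a smooth supersolution on $\R^n\times[0,T]$ with $\psi_t$, $D\psi$ and $D^2\psi$ bounded. If $U\leq\psi$ at $t=0$, then $U\leq\psi$. The same holds for subsolutions, with the inequalities reversed.
\end{lemma}

\begin{proof}
The function $U-\psi$ is bounded above. The operator is Lipschitz in $(p,X)$ on bounded sets, uniformly in $x$. Hence, for a large $K'$ and all $\delta\in(0,1)$, the function $\psi+\delta(\langle x\rangle+K't)$ is a strict supersolution. The difference between $U$ and this function attains its maximum. By the definition of viscosity solutions, it does so at $t=0$. Now let $\delta\to0$.
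\end{proof}

\section{Proof of Lemma \ref{lem:flat}}\label{app:B}

We may assume that $v(0)=0$. Multiply $v$ by a cutoff which equals $1$ on $B(0,2\rho)$ and vanishes outside $B(0,3\rho)$. This does not change $e_r[v]$ on $B(0,\rho)$ for $r\leq\rho$. The new function $v$ is $CL_1$-Lipschitz, and $\|Dv\|_{L^2}^2\leq C\rho^n$. For $|y|\leq1$ put
\[
h_r(x,y)=\frac{v(x+ry)-v(x)}r-Dv_r(x)\cdot y .
\]
The Fourier transform of $h_r(\cdot,y)$ is $\hat v(\xi)$ multiplied by
\[
\frac{e^{ir\xi\cdot y}-1}{r}-i\xi\cdot y\,\hat\eta(r\xi).
\]
This multiplier is bounded by $C|\xi|\min\{r|\xi|,(r|\xi|)^{-1}\}$. By Plancherel's theorem,
\[
\sum_k\int_{\R^n}\int_{B(0,1)}h_{2^k}(x,y)^2\,dy\,dx\leq C\|Dv\|_{L^2}^2\leq C\rho^n .
\]
Finally, $h_r(x,\cdot)$ is $CL_1$-Lipschitz and vanishes at $y=0$. Therefore
\[
e_r[v](x)^{n+2}=\sup_{|y|\leq1}|h_r(x,y)|^{n+2}\leq C\int_{B(0,1)}h_r(x,y)^2\,dy,
\]
and the lemma follows. \qed

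\end{document}
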